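# Occupation numbers and the density matrix for 1d impenetrable Bosons with a non-integrable interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest occupation numbers of the impenetrable Bose gas are of order $\sqrt N$. Luttinger liquid theory predicts that a further short range interaction changes this to $N^{1-1/(2K)}$, where $K$ is the Luttinger parameter. We prove this prediction for impenetrable bosons on a lattice with an arbitrary weak pair potential of finite range and of either sign, at almost every Fermi momentum. It follows from upper and lower bounds which determine the ground state density matrix to be $|x|^{-1/(2K)}$, up to powers of $\log|x|$. No exact solvability is assumed. The main step is an analogue of the strong Szegő theorem for the associated interacting Fermi system, obtained by a finite chiral gauge transformation within a convergent renormalisation group.

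## 1. Introduction

Ultra-cold atoms held in narrow tubes, with or without an optical lattice along the tube, can be made to repel so strongly that they behave as impenetrable particles [1, 2]. The basic question about the ground state of such a gas is how near it comes to Bose–Einstein condensation. Since real particles also interact at a distance, one wants an answer which does not depend on exact solvability. We study the lattice gas

$$H=-\tfrac12\sum_x\big(b_x^\dagger b_{x+1}+b_{x+1}^\dagger b_x\big)-\mu\sum_x n_x+\gamma\sum_{x,y}w(x-y)\,n_xn_y. \tag{1.1}$$

Here $n_x=b_x^\dagger b_x\in\{0,1\}$, and $w$ is any real even function of finite support with $w(0)=0$. Equivalently, (1.1) is a spin chain of XXZ type in a field. No exact solution is known when $w$ reaches beyond nearest neighbours.

Condensation is measured by the density matrix $\rho(x-y)=\langle b_x^\dagger b_y\rangle$. For a segment of $L$ sites, which holds $N\propto L$ particles on average, the occupation numbers $\lambda_0\ge\lambda_1\ge\cdots$ are defined by

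$$\sum_{y=1}^L\rho(x-y)\phi_k(y)=\lambda_k\phi_k(x),\qquad 1\le x\le L. \tag{1.2}$$

Much is known when the hard core is the only interaction. Girardeau's mapping to free fermions [3] led Lenard [4] to a Toeplitz determinant for the density matrix of the continuum gas. Widom [5] proved its $|x|^{-1/2}$ asymptotics, and McCoy [6] treated the lattice. Jimbo et al. [7] evaluated the bulk density matrix in terms of a Painlevé V transcendent. Forrester, Frankel, Garoni and Witte [8] gave Painlevé evaluations for finite systems, with the aim of deciding how general the law $\lambda_0\propto\sqrt N$ is. Claeys and Krasovsky [9] proved that law, with its constant, on the circle.

In the presence of further interactions, Luther and Peschel [10], Efetov and Larkin [11] and Haldane [12] predicted

$$\rho(x)\approx|x|^{-1/(2K)},\qquad \lambda_k\approx N^{1-1/(2K)}. \tag{1.3}$$

Here $K$ is $\pi$ times the product of the sound velocity and the density susceptibility. For models solvable by the Bethe ansatz, (1.3) has been derived from form factor series under hypotheses on their convergence [13, 14]. The underlying Gaussian free field has recently been obtained for a range of the six-vertex model [15].

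For non-integrable systems the constructive renormalisation group [16–18] applies at weak coupling. Benfatto and Mastropietro [19, 20] used it to prove the Luttinger liquid relations for the fermion, density and pair correlations of (1.1). Porta, Scola and Singh [21] extended the analysis to the response to slowly varying fields. All these observables are local in the fermions. The density matrix is not, since it contains a Jordan–Wigner string. Giuliani, Mastropietro and Toninelli [22] single out the exponents of such non-local observables as a problem left open by the method.

We will prove that for small $\gamma$ and almost every Fermi momentum,

$$\rho(x)=|x|^{-1/(2K)}(\log|x|)^{O(1)},\qquad \lambda_k=N^{1-1/(2K)}(\log N)^{O(1)}. \tag{1.4}$$

In Section 2 we state the results of [19, 20] that are needed, and bound $\rho$ on both sides by averages in which the string is smoothed on a logarithmic scale. The smoothed string still perturbs the fermions by an amount of order one on every larger scale, so it cannot be treated as a small source. Section 3 sets up the renormalisation group in a form which commutes exactly with chiral gauge transformations. In Section 4 one such transformation turns the string into an irrelevant perturbation. The scope of the result is discussed in Section 5.

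## 2. Formulations of $\rho(r)$

### 2.1 The ground state and the associated Fermi system

The ground state $\langle\cdot\rangle$ is the limit of the Gibbs state of an open chain, as first its length and then the inverse temperature $\beta$ tend to infinity. The operators $a_x=(-1)^{\sum_{y<x}n_y}b_x$ are fermionic, and (1.1) keeps its form with $a$ in place of $b$. The equilibrium state is unique for $\beta<\infty$ [23], so we may compute with periodic boundary conditions for the fermions.

We write $j_x=\frac i2(a_{x+1}^\dagger a_x-a_x^\dagger a_{x+1})$ for the current. Time $t$ is imaginary, and products are time ordered.

**Proposition 1** [19, 20]. *Let $\mu$ lie in a compact subset of $(-1,1)$ and let $\gamma$ be small. There are a Fermi momentum $p_F=\arccos(-\mu)+O(\gamma)$, a velocity $v=\sin p_F+O(\gamma)$, and a number*

$$K=1-\gamma\,\frac{\hat w(0)-\hat w(2p_F)}{\pi\sin p_F}+O(\gamma^2)$$

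*with the following properties.*

*(a) For some $A\ne0$, as $r\to\infty$,*

$$\langle a_0^\dagger a_r\rangle=\big(A\sin p_Fr+o(1)\big)\,r^{-(K+1/K)/2}. \tag{2.1}$$

*(b) For small $\mathbf k=(k_0,k)$, the Fourier transform of the truncated density–density correlation is*

$$\frac{K}{\pi v}\,\frac{v^2k^2}{k_0^2+v^2k^2}+O(|\mathbf k|^{1/2}). \tag{2.2}$$

*(c) For a function $\sigma(t,x)$ put*

$$O_\sigma=-\int dt\sum_x\Big(\frac1{Kv}\,\partial_t\sigma\;j_x-\frac{iv}{K}\,\partial_x\sigma\;n_x\Big). \tag{2.3}$$

*Let $\omega=\pm1$ and let $\sigma$ be a plane wave. Suppose that its momentum, and the two fermion momenta measured from $(0,\omega p_F)$, have moduli in $[\kappa,2\kappa]$. Then the Fourier transforms of*

$$\langle a(z);a^\dagger(z');O_\sigma\rangle\qquad\text{and}\qquad-\omega\big(\sigma(z)-\sigma(z')\big)\langle a(z)a^\dagger(z')\rangle$$

*differ by $O(\kappa^{-1/2})$.*

Part (a) is eq. (4) and Theorem 1.1 of [19], and (b) is eqs. (36)–(40) of [20]. Part (c) is the chiral Ward identity. It is eq. (35) of [19], transferred to the lattice by Lemma 3.1 and eq. (39) of [20], and written in our sign conventions.

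By the $f$-sum rule, the transform in (b) is $O(k^2/k_0^2)$. Using this for $|k_0|>|k|^{4/5}$ and (2.2) otherwise, integration over $k_0$ gives the static structure factor

$$S(k)=\frac{K|k|}{2\pi}+O(|k|^{6/5}). \tag{2.4}$$

Call $p$ Diophantine if there are $c,\theta>0$ such that $\operatorname{dist}(mp,2\pi\mathbb Z)\ge c|m|^{-\theta}$ for all integers $m\neq0$. Almost every $p$ is Diophantine.

**Theorem 1.** *Let $I\subset(0,\pi)\setminus\{\pi/2\}$ be compact. There is $\gamma_0=\gamma_0(w,I)>0$ with the following property. For $|\gamma|\le\gamma_0$ and Diophantine $p\in I$, the chemical potential can be tuned so that $p_F=p$, and then for some $C$ and all large $r$,*

$$(\log r)^{-C}\,r^{-1/(2K)}\le\rho(r)\le(\log r)^{C}\,r^{-1/(2K)}. \tag{2.5}$$

**Corollary 1.** *For each fixed $k$, $\lambda_k=L^{1-1/(2K)}(\log L)^{O(1)}$.*

*Proof* – The upper bound follows from the row sums in (1.2). For the lower bound, take $k+1$ intervals of length $l=L(\log L)^{-C'}$ at mutual distances of order $L$, and restrict $\rho$ to their normalised indicator functions. Since $\rho\ge0$, the diagonal entries are at least $c\,l^{1-1/(2K)}(\log L)^{-C}$. The other entries are $O(l\,L^{-1/(2K)}(\log L)^{C})$. For large $C'$ the diagonal dominates, and the min–max principle applies. □

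### 2.2 $\rho(r)$ and averages with smoothed symbols

Put

$$\mathcal L=\log r,\qquad \ell=\mathcal L^{b},\qquad n_1=2\lceil\mathcal L^2\rceil,$$

where $b$ is a large constant. A quantity of size $O(e^{-c\mathcal L^4})$ will be called *negligible*.

Let $\varphi$ be smooth and even, equal to $1$ near $0$, and supported in $[-1,1]$. Define real functions $f_i(x)=\int\hat f_i(k)e^{ikx}\,dk/2\pi$ by

$$\hat f_1=\frac{\pi\,\vartheta(k)}{K|k|},\qquad \hat f_2=\frac{\vartheta(k)}{ik},\qquad \vartheta(k)=\big(\varphi(\ell k)-\varphi(rk)\big)(1-e^{-ikr}), \tag{2.6}$$

and set $X_i=\sum_xf_i(x)n_x$. Thus $f_1$ has smoothed logarithmic singularities at $0$ and $r$, and $f_2$ has smoothed jumps there. We have $\langle X_i\rangle=0$ and $f_2(0)=f_2(r)$. From (2.4) and (2.6), up to terms $O(1)$,

$$f_1(0)-f_1(r)=\frac2K\log\frac r\ell,\qquad\langle X_1^2\rangle=\frac1K\log\frac r\ell,\qquad\langle X_2^2\rangle=\frac K{\pi^2}\log\frac r\ell. \tag{2.7}$$

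The next result, proved in Section 4, takes the place of the asymptotics of Toeplitz determinants.

**Proposition 2.** *In the setting of Theorem 1, let $X$ be $X_1$ or $X_2$. There is a function $W$, analytic for $|s|\le100$ and satisfying there*

$$W(s)=\tfrac12s^2\langle X^2\rangle+o(1), \tag{2.8}$$

*such that the Taylor coefficients of $\langle e^{sX}\rangle$ and $e^{W(s)}$ of order at most $n_1$ differ negligibly.*

*For $X=X_2$, the same holds for the coefficients of $\langle e^{sX}a_0^\dagger a_r\rangle$ and $G(s)e^{W(s)}$. Here $G$ is analytic and bounded by $r^C$ for $|s|\le4\pi/3$, and*

$$|G(i\pi)|\ge c\,r^{-(K+1/K)/2}\,(r/\ell)^{K}. \tag{2.9}$$

*Proof of Theorem 1* – Cauchy's estimate gives

$$\langle X^{n_1}\rangle\le r^C\,n_1!\,100^{-n_1}. \tag{2.10}$$

For the upper bound we use a complex rotation of the type of McBryan and Spencer [24]. Take $X=X_1$ and $T=n_1/10$. By (2.10), the event $|X|>T$ has probability at most $r^C10^{-n_1}$. For $|X|\le2T$, $\cosh X$ is at most twice its Taylor polynomial of degree $n_1$. Hence

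$$\langle e^{\pm X}1_{|X|\le2T}\rangle\le Ce^{\langle X^2\rangle/2}.$$

The operator $b_0^\dagger b_r$ raises $X$ by $\Delta=f_1(0)-f_1(r)\le T$, so

$$1_{|X|\le T}\,b_0^\dagger b_r=e^{-\Delta/2}\,1_{|X|\le T}\,e^{X/2}\,b_0^\dagger b_r\,e^{-X/2}\,1_{|X|\le2T}.$$

The Cauchy–Schwarz inequality and (2.7) now give

$$\rho(r)\le Ce^{-\Delta/2+\langle X^2\rangle/2}\le C(r/\ell)^{-1/(2K)}.$$

For the lower bound take $X=X_2$. On an open chain $e^{-\beta H}$ has non-negative entries in the occupation basis. The entries of $b_0^\dagger b_r$ are the absolute values of those of $e^{i\pi X}a_0^\dagger a_r$. Therefore

$$\rho(r)\ge|\langle e^{i\pi X}a_0^\dagger a_r\rangle|.$$

Expand the exponential with remainder of order $n=n_1/2$. By (2.10), the error is at most $\pi^n\langle X^{2n}\rangle^{1/2}/n!\le r^C(2\pi/100)^n$. The corresponding error for $Ge^W$ at $s=i\pi$ is at most $r^C(3/4)^n$. Both are smaller than any power of $r$, so (2.7)–(2.9) give

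$$\rho(r)\ge c\,r^{-(K+1/K)/2}(r/\ell)^{K}(r/\ell)^{-K/2}=c\,\ell^{-K/2}r^{-1/(2K)}.\qquad\square$$

## 3. Effective potentials and their flow

The parameters introduced below are fixed in the order $\varrho$, $M$ (both large), then $\varepsilon$, $\Lambda$, $\gamma_0$ (all small). In expressions of the form $C/M$, the constant $C$ is independent of $M$. Other constants may depend on $M$.

### 3.1 Functionals and norms

Consider four species of Grassmann fields $\psi_\omega(z),\bar\psi_\omega(z)$, with $z\in\mathbb R^2$ and $\omega=\pm$. Let $\mu_g$ be the Gaussian measure with $\langle\psi\bar\psi\rangle=g$. Fix a radial cut-off $0\le\chi(k)\le1$ of Gevrey class $3/2$, equal to $1$ for $|k|\le\frac12$ and to $0$ for $|k|\ge1$. Put

$$D_\omega=\partial_0-i\omega\partial_1,\qquad \mathsf C=\chi/D,\qquad\Gamma=(1-\chi)/D. \tag{3.1}$$

The kernel of $\Gamma$ is integrable and decays like $e^{-c|z|^{2/3}}$.

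A *functional* is a series of monomials in the fields, integrated against complex measures $W_n$. Two functionals are identified if they agree on fields with Fourier support in $|k|\le2$. The *chiral charge* of a monomial is the number of its factors $\psi_+,\bar\psi_-$ minus the number of its factors $\psi_-,\bar\psi_+$.

Let $\tau$ be the length, in the metric $d(z,z')=|z-z'|^{1/2}$, of the shortest tree connecting a given set of points, additional vertices being allowed. For a functional $B$ anchored at a point $\xi$, and for a sum $V=\sum_{\xi\in\mathbb Z^2}V_\xi$, define

$$|B|_\xi=\inf\sum_n\varrho^n\!\int e^{\tau(\xi,z_1,\dots,z_n)}\,d|W_n|,\qquad \|V\|_q=\big\|(|V_\xi|_\xi)_\xi\big\|_{\ell^q}. \tag{3.2}$$

The sum includes the species, and the infimum is over representatives. When several values of $q$ are used for one $V$, they refer to the same decomposition, which is carried along by the expansions. Constant terms are discarded unless $q=1$. Replacing $(\varrho,\tau)$ by $(\varrho/2,\tau/2)$ defines the *weak* norms, and replacing it by $(100\varrho,100\tau)$ defines the *strong* norms.

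The first estimate is the standard one of [25, 26].

**Proposition 3.** *Let $|g(z,z')|\le Ae^{-c|z-z'|^{2/3}}$, and let $g$ have Gram constant at most $\varrho/4$. Then $F(V)=\log(\mu_g*e^V)$ is analytic for even $V$ with $\|V\|_\infty$ small in terms of $A$ and $c$. There*

$$\big|F^{(k)}(V)[B_1,\dots,B_k]\big|^{\rm weak}_{\xi_1}\le C_k\,e^{-\tau(\xi_1,\dots,\xi_k)/4}\prod_i|B_i|_{\xi_i},\qquad C_1=2. \tag{3.3}$$

*Proof* – By the Battle–Brydges–Federbush formula, a truncated expectation of $n$ monomials is a sum over spanning trees. Each term is a product of $n-1$ covariances and an averaged Gram determinant.

Allot the weights $\varrho/2$, $\varrho/4$, $\varrho/4$ to a field according as it is external, lies in the determinant, or lies on the tree. The sum over trees and over the fields on them then costs $n!\,C^n$, and the factorial is cancelled by the one in the series for $F$. Of the weight $e^\tau$ of each vertex, one half pays for the weight of the output and one quarter for the decay in (3.3). The last quarter pays for the sum over its anchor, performed from the leaves inwards. For $k=1$ the term of order zero in $V$ is $\mu_g*B_1$, whose weak norm is at most $|B_1|$. □

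By Young's inequality, $F'$ is bounded in each $\|\cdot\|_q$, and $F''$ is bounded from $\|\cdot\|_2\times\|\cdot\|_2$ to $\|\cdot\|_1$.

Consider now a term of degree $n$, with $n_a$ factors of species $a$. We say that it has *dimension* at least $\delta$ in either of two cases:

- $\delta\le n/2+\sum_a(n_a-1)_+$.
- $\delta\le n/2+j$ with $j\in\{1,2\}$, and the terms with fewer than $j$ derivatives cancel when the fields are Taylor expanded. The expansion is about the anchor or, for a translation invariant kernel, about one of its points.

**Proposition 4.** *Let $B$ have dimension at least $\delta>0$. After the substitution $\psi(z)\mapsto M^{-1/2}\psi(z/M)$ in all fields, its strong norm is at most $(C/M)^\delta$ times the weak norm of $B$. In $\|\cdot\|_q$ there is a further factor $M^{2-2/q}$.*

*Proof* – The fields supply $M^{-n/2}$. Each field may be convolved with a fixed Gevrey multiplier equal to $1$ on $|k|\le2$. Hence $\psi(z/M)-\psi(z'/M)$ has a kernel of mass at most $C|z-z'|/M$. The second order Taylor remainder has one of mass at most $C|z-z'|^2/M^2$. This gives the factor $M^{-j}$ in the second case.

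In the first case, order the points of each species along a tour of the tree and use

$$\psi(z_1)\cdots\psi(z_m)=\psi(z_1)\prod_{i\ge2}\big(\psi(z_i)-\psi(z_{i-1})\big).$$

A tour has length at most $2\tau$, so the distances contribute at most $C^ne^{\tau/4}$. The remaining weight $e^{\tau/4}$ dominates the strong weight after rescaling, because $\tau$ shrinks by $\sqrt M$. All factors $C^n$ are absorbed, since each term carries $M^{-n/2}$. Finally, $O(M^2)$ old anchors merge into each new one. □

### 3.2 Two Gaussian maps

For linear operators $g,Q,E,\bar E$ define

$$(\mathcal G\Phi)(\psi,\bar\psi)=e^{\bar\psi Q\psi}\,(\mu_g*\Phi)(E\psi,\bar\psi\bar E).$$

Gaussian integration gives

$$\int\mathcal G\Phi\,d\mu_{\mathsf C'}=\det(1-\mathsf C'Q)\int\Phi\,d\mu_{\mathsf C}\qquad\text{if}\quad \mathsf C=g+E(1-\mathsf C'Q)^{-1}\mathsf C'\bar E. \tag{3.4}$$

We use this identity only on a torus, where $\mathsf C$ and $\mathsf C'$ have finite rank.

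The first map is a renormalisation step with field rescaling $\zeta$, in the manner of [16]. Put $\chi'(k)=\chi(Mk)$, $\mathsf C'=\chi'/D$, and

$$E=\bar E=\frac1{\zeta\chi'+\zeta^{-1}(1-\chi')},\qquad Q=(\zeta-\zeta^{-1})ED,\qquad g=\frac{\chi-\zeta E\chi'}D. \tag{3.5}$$

Then $1-\mathsf C'Q=E/\zeta$, so the condition in (3.4) holds. Where $\chi'=1$ we have $g=0$ and $E=\zeta^{-1}$.

Let $\mathcal R_\zeta V$ be $\log\mathcal Ge^V$, rescaled as in Proposition 4. The Gram constant of $g$ is bounded independently of $M$. So for $|\zeta-1|+\|V\|_\infty$ small,

$$\text{the part of dimension}\ge\delta\text{ of }\mathcal R_\zeta'(V)B\text{ has strong norm}\le(C/M)^\delta|B|. \tag{3.6}$$

In particular, once constants are removed, $\mathcal R'_\zeta$ has norm at most $\frac14$ in $\|\cdot\|_1$, and at most $M^2$ in every $\|\cdot\|_q$.

The second map, $\mathcal S_\alpha$, implements the gauge transformation $\psi_\omega\mapsto e^{\alpha_\omega(z)}\psi_\omega$. Let $A$ be multiplication by $D_\omega\alpha_\omega$, assumed small. Take $\mathsf C'=\mathsf C$ and

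$$E=e^\alpha(1+\Gamma A)^{-1},\quad\bar E=(1+A\Gamma)^{-1}e^{-\alpha},\quad Q=-A(1+\Gamma A)^{-1},\quad g=e^\alpha\Gamma\bar E-\Gamma. \tag{3.7}$$

The condition in (3.4) follows from $(D+A)^{-1}=e^{-\alpha}D^{-1}e^\alpha$ and the resolvent identity for $D^{-1}=\mathsf C+\Gamma$. Using $e^\alpha A=[D,e^\alpha]$ and $dQ=-\bar E\,dA\,E$, we also find

$$g=(\chi e^\alpha\Gamma-\Gamma e^\alpha\chi)\bar E,\qquad d\log\det(1-\mathsf CQ)=\operatorname{Tr}(\mathsf C-g)\,dA=-\operatorname{Tr}g\,dA. \tag{3.8}$$

The last equality holds because $A$ has mean zero.

The two maps commute. To see this, introduce as in [27] the operators

$$\Psi=\psi+\Gamma\,\partial_{\bar\psi},\qquad\Pi=\partial_{\bar\psi}-D\Psi.$$

Every Gaussian map satisfies

$$\mathcal G\,\partial_{\bar\psi}=\bar E^{-1}(\partial_{\bar\psi}-Q\psi)\,\mathcal G,\qquad\mathcal G\,\psi=\big(E\psi+g\bar E^{-1}(\partial_{\bar\psi}-Q\psi)\big)\mathcal G.$$

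These relations and their analogues for the conjugate fields determine $\mathcal G$ up to a scalar. Substitution shows that (3.5) carries $(\Psi,\Pi)$ to $(\zeta^{-1}\Psi',\zeta\Pi')$, where the primes refer to $\chi'$. Likewise (3.7) carries $(\Psi,\Pi)$ to $(e^\alpha\Psi,e^\alpha\Pi)$. Hence, up to a scalar,

$$\mathcal G\,\mathcal S_\alpha=\mathcal S'_\alpha\,\mathcal G. \tag{3.9}$$

### 3.3 The flow of the potential

We use the Grassmann integral representation of the Gibbs state [28, 29]. Fix $p\in I$, and put $\mu=-\cos p+\Lambda\nu$ and $z=\Lambda(t,x/\sin p)$. In the corresponding momenta, the inverse free propagator near $(0,\omega p)$ is $\Lambda(D_\omega+q_\omega-\nu)$, with $q_\omega=O(\Lambda k_1^2)$.

Split off from the propagator the two terms $\Lambda^{-1}\chi/(D_\omega+\chi(q_\omega-\nu))$. They describe the field

$$\Theta_0\sum_\omega e^{i\omega px}\psi_\omega(z),\qquad\Theta_0^2=\Lambda/\sin p,$$

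with measure $e^{\bar\psi(\nu-q)\psi}d\mu_{\mathsf C}$. The rest of the propagator vanishes where $\chi=1$ and has the decay required in Proposition 3. By Pedra and Salmhofer [28] it has a determinant bound uniform in temperature and volume, which serves in place of a Gram constant.

Integrating out this remainder gives an effective potential $V_0$. Put $\mathcal N=\sum_\omega\int\bar\psi_\omega\psi_\omega$. For $\Lambda$ and then $\gamma_0$ small,

$$\|V_0-\nu\mathcal N\|^{\rm strong}_\infty\le\varepsilon^2\qquad(|\nu|\le2\varepsilon).$$

Define $V_{h+1}=\mathcal R_{\zeta_h}V_h$, with $\zeta_h$ to be chosen. These potentials inherit number conservation and the translation invariance of $H$. They also inherit the reflection $(z_1,\omega)\mapsto(-z_1,-\omega)$, and complex conjugation combined with $k_0\mapsto-k_0$. For a term of degree $n$ and chiral charge $m$, conservation of lattice momentum reads

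$$mp+\textstyle\sum_i k_i\in2\pi\mathbb Z,\qquad|\sum_i k_i|\le Cn\Lambda M^{-h}. \tag{3.10}$$

Let $V^{\rm s}_h$ be the average of $V_h$ over chiral rotations and continuous translations, and put $V_h^{\rm a}=V_h-V_h^{\rm s}$. Since $p\in I$, (3.10) shows that $V_h^{\rm a}$ has degree at least six.

That the flow stays bounded is known in other schemes [17, 18]. In the present one it follows quickly from (3.9).

**Proposition 5.** *There are real $\nu$ and $\zeta_h=1+O(\varepsilon)$ such that $\|V_h\|_\infty^{\rm strong}=O(\varepsilon)$ for all $h$.*

*Proof* – The functional $\mathcal RV_h^{\rm s}$ is symmetric, so (3.6) with $\delta=3$ gives $\|V_h^{\rm a}\|_\infty=O(2^{-h}\varepsilon^2)$ while the flow stays small. By the implicit function theorem, choose $\zeta_h$ so that the quadratic kernel of $V_{h+1}$ has no term linear in $k_0$. By the symmetries,

$$V_h^{\rm s}=\nu_h\mathcal N+\delta_h\sum_\omega\int\bar\psi_\omega(-i\omega\partial_1)\psi_\omega+4\pi l_h\int\bar\psi_+\psi_+\bar\psi_-\psi_-+I_h.$$

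The coefficients are real, $I_0=O(\varepsilon^2)$, and $I_h$ has dimension at least three for $h\ge1$.

Suppose that $|\nu_k|\le\varepsilon$ and $\|V_k\|_\infty\le\varepsilon^{2/3}$ for $k\le h$. The nonlinear terms of $\mathcal R$ are then $O(\varepsilon^{4/3})$. At the linear level the three explicit terms reproduce themselves, with $\nu$ multiplied by $M$, because $g(0)=0$. The part of $I$ of degree at least four contracts by (3.6). It drives $\zeta-1$, and the two together drive the quadratic part of $I$, which also contracts. Hence

$$\|I_{k+1}\|_\infty^{\rm strong},\quad\zeta_k-1,\quad\nu_{k+1}-M\nu_k\;=\;O(\varepsilon^{4/3}). \tag{3.11}$$

It remains to bound $\delta$ and $l$. For linear $\alpha_\omega=a_\omega\cdot z$, let

$$\mathcal J_k=\partial_s\log\mathcal S_{s\alpha}e^{V_k^{\rm s}}\big|_{s=0}.$$

This is the sum of three contributions: the term $-\bar\psi A\psi$, the variation of $V_k^{\rm s}$ under $E$ and $\bar E$, and the contractions with $\dot g=[\alpha,\Gamma]-\Gamma A\Gamma$. It is translation invariant, and equals $-\bar\psi A\psi+O(\varepsilon^{2/3})$.

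Angular integration eliminates the term $\chi(1-\chi)/D^2$ from $\dot g(0)$, leaving

$$\dot g_\omega(0)=-i\int\frac{d^2k}{(2\pi)^2}\frac{a_\omega\cdot\nabla\chi}{ik_0+\omega k_1}=\frac{a_{\omega,0}+i\omega a_{\omega,1}}{4\pi}.$$

The coefficient of $\bar\psi_\omega\psi_\omega$ in $\mathcal J_k$ at zero momentum is therefore

$$-(a_{\omega,0}+l_ka_{-\omega,0})+i\omega\big((1-\delta_k)a_{\omega,1}+l_ka_{-\omega,1}\big)+O(\varepsilon^{4/3}). \tag{3.12}$$

The derivative of (3.9) is a local identity between kernels, so it holds for linear $\alpha$. With $T_k=\mathcal R'_{\zeta_k}(V_k^{\rm s})$, it gives

$$M^{-1}T_k\mathcal J_k=\mathcal J_{k+1}+O(2^{-k}\varepsilon^2).$$

Let $\mathcal J^{1},\mathcal J^{2}$ correspond either to the pair $\alpha=z_0,\ i\omega z_1$, which is even under reflection, or to the odd pair $\alpha=\omega z_0,\ iz_1$. Let $c_k$ be the ratio of the coefficient (3.12) of $\mathcal J^2_k$ to that of $\mathcal J^1_k$. It is independent of $\omega$ by parity.

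Then $Y_k=\mathcal J_k^2-c_k\mathcal J_k^1$ has dimension at least two, $Y_0=O(\varepsilon)$, and

$$M^{-1}T_kY_k=Y_{k+1}+(c_{k+1}-c_k)\mathcal J^1_{k+1}+O(2^{-k}\varepsilon^2).$$

Separating the zero momentum coefficient from the rest and using (3.6), we obtain

$$|c_{k+1}-c_k|\le C\|Y_k\|_\infty+O(2^{-k}\varepsilon^2),\qquad\|Y_{k+1}\|_\infty\le\tfrac14\|Y_k\|_\infty+O(2^{-k}\varepsilon^2).$$

Thus $c_{h+1}=1+O(\varepsilon)$, uniformly in $h$. By (3.12) the two ratios are $1-\delta\mp2l+O(\varepsilon^{4/3})$. Hence $\delta_{h+1},l_{h+1}=O(\varepsilon)$, which closes the induction on $\|V_k\|_\infty$.

Finally we choose $\nu$. Suppose that $\nu_h$ ranges over $[-\varepsilon,\varepsilon]$ as $\nu$ ranges over a closed interval. By (3.11) and continuity, $\nu_{h+1}$ does so on a closed subinterval. Take $\nu$ in the intersection of these intervals. □

### 3.4 Localised perturbations

Let $U$ be a perturbation of $V_h$ with $\|U\|_1$ small. Odd functionals are admitted when multiplied by Grassmann parameters. Starting from $U_h=U$, let $U_{k+1}$ be $\mathcal R_{\zeta_k}(V_k+U_k)-\mathcal R_{\zeta_k}V_k$ with its constant term removed. Let $\mathcal W_h[U]$ be the sum of the removed constants. By (3.6) the sum converges geometrically and is analytic in $U$.

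**Proposition 6.** *$\mathcal W_h[U]$ is the limit of the logarithm of the ratio of the perturbed and unperturbed partition functions.*

*Proof* – On a torus whose length is at least $\beta$, apply the same maps with periodised covariances. The estimates hold uniformly until the rescaled inverse temperature $\beta_k=\Lambda\beta M^{-k}$ falls below $\pi$, when $\mathsf C$ vanishes.

Lift each tree in Proposition 3 to the plane. Terms of diameter greater than $\beta_k/4$ are small because of their weight. In the other terms only the entries of the determinant change, by $O(e^{-c\sqrt{\beta_k}})$. So the distance $e_k$ between the potential on the torus and the periodisation of $V_k$ obeys

$$e_{k+1}\le M^2e_k+O(\varepsilon e^{-c\sqrt{\beta_k}}),$$

and the initial step gives an error of the same kind. Hence $e_k=O(\varepsilon/\beta_k)$. The contraction in $\|\cdot\|_1$ therefore holds at every step, and dominated convergence applies. □

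We record two consequences. First, $V=0$, $\zeta=1$ is itself a trajectory. So each derivative of $\mathcal W_h$ at $0$ is within $O(\varepsilon)$ of the corresponding truncated expectation for $\mu_{\mathsf C}$.

Second, let $B_k,B_k'$ be the images of two anchored functionals under the linearised flow, with anchors $\xi_k,\xi_k'$. The chain rule and (3.3) give

$$\mathcal W_h''[B,B']=\sum_{k\ge h}\Phi_k(B_k,B_k'),\qquad|\Phi_k(B_k,B_k')|\le Ce^{-d(\xi_k,\xi'_k)/4}|B_k||B_k'|. \tag{3.13}$$

The bilinear forms $\Phi_k$ are Lipschitz functions of the sequence of potentials, in $\sup_k\|\cdot\|_\infty$.

Next consider the fermion field, and put $\Theta_h=\Theta_0\prod_{k<h}M^{-1/2}\zeta_k^{-1}$. A field smeared so that its momenta lie where $\chi'=1$ is simply multiplied by $M^{-1/2}\zeta^{-1}$ at each step. By translation covariance, the image $B_h$ of $a_x$ therefore has linear coefficients exactly $\Theta_he^{i\omega px}$ at zero momentum.

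The rest $Y_h$ of $B_h$ has dimension at least $3/2$, and

$$|Y_{h+1}|\le(C/M)^{3/2}|Y_h|+O(\varepsilon\Theta_h).$$

Hence

$$B_h=\Theta_h\Big(\sum_\omega e^{i\omega px}\psi_\omega(\xi_h)+O(\varepsilon)\Big), \tag{3.14}$$

and similarly for $a_x^\dagger$.

The same argument applies to $\psi_\omega(\xi)$ under the maps $T_k$, starting at any step. Split a general odd anchored functional into its linear local part and a remainder, and repeat the splitting on the image of the remainder at each step. Summing the resulting geometric series gives

$$|T_{h-1}\cdots T_kB|\le C(\Theta_h/\Theta_k)|B|. \tag{3.15}$$

Write $\Theta(r)=\Theta_h$ for an $h$ with $M^h\asymp r$. By (3.13) and (3.14), $|\langle a_0^\dagger a_r\rangle|\le C\Theta(r)^2$.

For the combination $a_{r+1}+a_{r-1}-2\cos p\;a_r$ the linear coefficients vanish at every step, so its correlation with $a_0^\dagger$ is $O(r^{-5/4})$. Comparison with (2.1) shows that $p_F=p$. Applying (2.1) at $r$ or at $r+1$ then gives

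$$\Theta(r)^2\ge c\,r^{-(K+1/K)/2}. \tag{3.16}$$

## 4. Evaluation of the smoothed averages

In this section $x\preceq y$ means $x\le\mathcal L^Cy$ for large $r$, with $C$ independent of $b$.

### 4.1 Removal of the source

Let $f$ be $f_1$ or $f_2$, and define

$$u=\frac{\operatorname{sgn}t}2\int\hat f\,e^{ikx-v|kt|}\frac{dk}{2\pi},\qquad\sigma=-\frac K2\int\operatorname{sgn}(k)\,\hat f\,e^{ikx-v|kt|}\frac{dk}{2\pi}. \tag{4.1}$$

For $t\ne0$ these satisfy

$$\partial_tu=-\frac{iv}K\partial_x\sigma,\qquad-i\partial_xu=\frac{\partial_t\sigma}{Kv}. \tag{4.2}$$

A dyadic decomposition in $k$ gives, for $j=1,2$,

$$|\nabla^j\sigma|\le C\Big(1+\frac{|t|+|x|}r\Big)^{-10}\sum_{y\in\{0,r\}}\big(\ell+|t|+|x-y|\big)^{-j}. \tag{4.3}$$

The same bound holds for $j=0$ with an extra factor $\mathcal L$. The jump of $\nabla\sigma$ at $t=0$ obeys the bound for $j=1$.

Let $\mathsf m$ be the right side of (4.3) for $j=1$. Sampled on unit squares, it satisfies $\|\mathsf m\|_\infty\le C/\ell$ and $\|\mathsf m\|_2^2\le C\mathcal L$. The oscillations of $\nabla\sigma$ over these squares have sum $O(\mathcal L)$.

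Put $N_t=s\sum_xu(t,x)n_x$, with $u$ periodised on the torus. The Hamiltonian $e^{-N_t}He^{N_t}+\partial_tN_t$ has the propagator $e^{-N_t}e^{-(t-t')H}e^{N_{t'}}$. Since $u$ jumps by $f$ at $t=0$, using this Hamiltonian in place of $H$ surrounds an observable at time zero by two factors $e^{sX/2}$.

The resulting perturbation of the action is quadratic in the fermions and involves only gradients of $u$. By (4.2), its term of first order is $sO_\sigma$, apart from second derivatives of $u$.

Put $n_2=\lceil\mathcal L^4\rceil$, and choose $h_1$ with $M^{h_1}\asymp n_2^{\theta+2}$. Apply the initial step and $h_1$ further steps to the perturbed theory, with $a_0^\dagger$ and $a_r$ inserted. This gives a potential $V_{h_1}+U(s)$, anchored functionals $B(s),B'(s)$, and a negligible term bilinear in the insertions. These steps cost a factor $C^{h_1}\preceq1$. So for $|s|\le\ell^{1/4}$,

$$\|U\|_\infty\preceq\frac{|s|}\ell,\quad\|U\|_2\preceq|s|,\quad\|U-s\dot U\|_1\preceq|s|^2,\quad|B(s)-B(0)|\preceq\frac{|s|}\ell, \tag{4.4}$$

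and likewise for $B'$. A dot denotes $\partial_s$ at $s=0$.

By (3.10) and the Diophantine condition, $V_h^{\rm a}$ has no terms of degree at most $n_2$ when $h\ge h_1$. Its strong norm is bounded, so it is negligible. Each power of $s$ carries a spatial momentum of at most $1/\ell$. So for $b$ large, the terms of $U$ of degree at most $n_2$ and non-zero chiral charge vanish to order $n_1$ in $s$.

We now construct $W$ and $G$ in three steps.

1. Delete all terms of degree greater than $n_2$ from $V_{h_1},U,B,B'$, and the terms of non-zero chiral charge from $U$. Mark the results by $\flat$.
2. Choose representatives, translation invariant for $V^\flat$, and apply $\mathcal S_\alpha$ with $\alpha_\omega=-s\omega\sigma$. Put
$$\hat U=\log\mathcal S_\alpha e^{V^\flat+U^\flat}-V^\flat-\log\det(1-\mathsf CQ),$$
where the last term is defined by (3.8). Let $\hat B,\hat B'$ be the images of $B^\flat,B'^\flat$. Discard the bilinear term.
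3. Continue with the flow of Section 3.4, using $V_h^{\rm s}$ in place of $V_h$. Let $W(s)$ be the sum of all constants free of insertions, and $G(s)$ the sum of those bilinear in the insertions.

The flow in step 3 conserves chiral charge exactly.

**Proposition 7.** *(a) $W$ and $G$ have the Taylor coefficients asserted in Proposition 2.*

*(b) For $|s|\le\ell^{1/4}$, $\hat U$ obeys the bounds (4.4). The component of $\hat B$ of chiral charge $m$ is $e^{-sm\sigma(\xi)}\hat B^{(m)}$, where $\xi$ is the anchor and*

$$|\hat B^{(m)}(s)-\hat B^{(m)}(0)|\preceq|s|/\ell.$$

*The same holds for $\hat B'$.*

*(c) Apart from a constant and a term of norm $\|\cdot\|_1\preceq1$, the first order coefficient of $\hat U$ is*

$$P=\sum_{\mu=0,1}\int\partial_\mu\sigma(z)\,O^\mu(z)\,dz.$$

*Here $O^\mu(z)$ is the translate of a functional $O^\mu$ of chiral charge zero, independent of $\sigma$, with $|O^\mu|_0\preceq1$.*

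*Proof* – (a) For $|s|\le r^{-4}$ all perturbations are small in $\|\cdot\|_1$, and $\mathcal S_\alpha$ may be applied without truncation. By (3.4) on the torus and Proposition 6, it does not change the averages once the determinant is removed.

Deleting the charged terms of $U$ of degree at most $n_2$ does not affect coefficients of order at most $n_1$. Every other change is negligible on this disc. It remains so because the maps are Lipschitz and the flow contracts. Cauchy's estimate then loses only $r^{4n_1}=e^{O(\mathcal L^3)}$.

(b) Perform $\mathcal S_\alpha$ in four stages: multiply the fields by $e^{\pm\alpha}$; convolve with the covariance $\tilde g=e^{-\alpha}ge^\alpha$; substitute $(1+\Gamma A)^{-1}\psi$ and $\bar\psi(1+A\Gamma)^{-1}$; and add $\bar\psi Q\psi$.

The first stage multiplies a kernel of charge $m$ by $e^{-sm\sigma(\xi)}$, and by the exponential of at most $n_2$ differences $\pm s(\sigma(z_i)-\sigma(\xi))$. From (4.3),

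$$|\sigma(z)-\sigma(z')|\preceq\min(|z-z'|/\ell,1)\le\ell^{-1/2}d(z,z').$$

The second factor is therefore $e^{o(1)\tau}$, and it is absorbed by the strong norm.

In the other stages only differences of $\sigma$ occur. By (3.8), $\tilde g$ has a bounded kernel with the decay required in Proposition 3. It also has a bounded Gram constant, for the following reason. The function $\alpha$ is Lipschitz and $\Gamma$ gains one derivative. So on a unit square $\Delta$ with centre $y$, the function $e^{-\alpha(y)}g(\cdot,z')e^{\alpha(z')}$ has $H^2$ norm at most $Ce^{-d(y,z')}$. Point evaluation is bounded on $H^2(\Delta)$, which gives a Gram representation in $\bigoplus_\Delta H^2(\Delta)$.

Hence all four stages are analytic in $s$. Each derivative in $s$ supplies a factor $\mathsf m(\xi)$, multiplied by powers of $\mathcal L$ and by powers of distances, and the weights absorb the latter. For the determinant, (3.8) gives a contribution $\preceq|s|^2\|\mathsf m\|_2^2$. Taylor's formula and (4.4) now give (b).

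(c) The first order term is linear in the gradients and differences of $\sigma$. Replace $\sigma$ by its linear approximation at the anchor. The error in $\|\cdot\|_1$ is controlled by the sum of the oscillations of $\nabla\sigma$. In the part coming from $O_\sigma$, the sum over lattice sites equals an integral by Poisson summation, since the total spatial momentum is less than $2\pi$. □

### 4.2 The first order term

Write $h=h_1+k$ and $P_h=T_{h-1}\cdots T_{h_1}P$. For general $O^\mu$ the term $P_h$ would be marginal in $\|\cdot\|_2$. Here the chiral Ward identity makes it decay.

**Proposition 8.** $\|P_h\|_2\preceq2^{-k}$.

*Proof* – If $2^k\ge r^2$, this follows from $\|P\|_1\le r^2$ and the contraction in $\|\cdot\|_1$. So assume $2^k<r^2$, and write

$$M^kT_{h-1}\cdots T_{h_1}O^\mu=\sum_\omega c^\mu_{\omega,h}\,\bar\psi_\omega(0)\psi_\omega(0)+Y_h^\mu,$$

where $Y_h^\mu$ has dimension at least two. The norm $\|\nabla\sigma\|_{L^2}$ is scale invariant, so it suffices to show that $|c_h|+|Y_h|\preceq2^{-k}$. By (3.6),

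$$|Y_{h+1}|\le(C/M)|Y_h|+O(\varepsilon)|c_h|. \tag{4.5}$$

To bound $c_h$ we use test functions $\sigma^*,\eta,\eta'$ which are fixed in the coordinates of step $h$. Their Fourier transforms are non-negative and supported in small balls within $|k|\le\frac18$. The three centres conserve momentum, and the balls satisfy the condition on momenta in Proposition 1(c).

Repeat the construction of Section 4.1 to first order, with source $O_{\sigma^*}$ and with $\alpha_\omega=-\omega\sigma^*$. Insert fermions smeared with $\eta,\eta'$ near momentum $\omega p$. At step $h$ these insertions are exactly $\Theta_h\psi_\omega(\eta)$ and $\Theta_h\bar\psi_\omega(\eta')$.

Since $\Gamma$ annihilates $\eta$, $\eta'$ and their products with $\sigma^*$, the map $\mathcal S_\alpha$ acts on the insertions to first order as multiplication by $\pm\alpha$. This produces precisely the second expression in Proposition 1(c). By (3.4), the difference of the two expressions there is therefore the correlation of the insertions with the transformed source.

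Take $\kappa\asymp M^{-h}$. After smearing, this difference is $O(\kappa^{3/2})$, while $\Theta_h^2\ge c\kappa^{5/4}$. The remainder in Proposition 7(c) has contracted by $4^{-k}$. The truncation errors are negligible, because $M^k\le r^C$. If $P_h^*$ denotes $P_h$ formed with $\sigma^*$, we conclude that

$$\big|\mathcal W_h'''[P_h^*,\psi_\omega(\eta),\bar\psi_\omega(\eta')]\big|\preceq M^{-h/4}+4^{-k}\preceq2^{-k}.$$

On the other hand, by the first consequence of Proposition 6, this derivative equals

$$\pm\sum_\mu c^\mu_{\omega,h}\int(\eta\mathsf C_\omega)\,\partial_\mu\sigma^*\,(\mathsf C_\omega\eta')+O\big(|Y_h|+\varepsilon|c_h|\big).$$

The vector of integrals is non-zero and nearly parallel to the momentum of $\sigma^*$. Two choices of that momentum therefore give

$$|c_h|\le C|Y_h|+\mathcal L^C2^{-k}.$$

Substituting in (4.5) gives $|Y_{h+1}|\le\frac14|Y_h|+\mathcal L^C2^{-k}$, and the result follows. □

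### 4.3 Proof of Proposition 2

Let $\hat U_h$ be the flow of $\hat U$, and put $R_h=\hat U_h-sP_h$. As long as $\hat U_h$ and $sP_h$ are small in $\|\cdot\|_\infty$, (3.3) and (3.6) give

$$\|R_{h+1}\|_1\le\tfrac14\|R_h\|_1+C\|\hat U_h\|_2^2\le\tfrac13\|R_h\|_1+C|s|^2\|P_h\|_2^2.$$

Here we have used $\|R_h\|_2^2\le\|R_h\|_\infty\|R_h\|_1$. By Propositions 7 and 8,

$$\|R_h\|_1\preceq(1+|s|^2)2^{-k},\qquad\|\hat U_h\|_\infty+\|sP_h\|_\infty\preceq(1+|s|^2)\min\big(M^{2k}/\ell,\;2^{-k}\big).$$

So there is $c>0$ such that, for $b$ large and $|s|\le\ell^{c}$, the smallness assumption persists at every step and

$$\sum_h\|\hat U_h\|_\infty\le\ell^{-c}. \tag{4.6}$$

The constants produced by the linear flow of $sP$ are linear in $s$. The remaining constants have sum $\preceq1+|s|^2$. By Cauchy's estimate on $|s|=\ell^c$, the coefficient of $s^n$ in $W$ is $\preceq\ell^{-c(n-2)}$ for $n\ge3$. The first two coefficients are fixed by Proposition 7(a). This proves (2.8).

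Now take $f=f_2$. From (4.1),

$$\sigma(0,0)=-\sigma(0,r)=\frac{iK}{2\pi}\log\frac r\ell+O(1).$$

By Proposition 7(b) and conservation of chiral charge,

$$G(s)=\sum_{m\text{ odd},\ |m|\le n_2}e^{-2sm\sigma(0,0)}\,G_m(s). \tag{4.7}$$

Here $G_m$ is the sum (3.13) for $\hat B^{(m)}$ and $\hat B'^{(-m)}$ along the potentials $V_h^{\rm s}+\hat U_h$. The exponential in (4.7) is at most $(Cr/\ell)^{K|sm|/\pi}$ in modulus.

Suppose first that $|m|\ge3$. A monomial of charge $m$ has at least $|m|$ factors drawn from two species. Its dimension is therefore at least $\frac32|m|-2\ge\frac56|m|$. By (3.6), each insertion shrinks by at least $M^{-4|m|/5}$ at every step. Since $|m|\le n_2$, (3.13) gives

$$|G_m|\le(\mathcal L^Cr^{-8/5})^{|m|}.$$

We may assume $|K-1|\le\frac1{20}$. These terms of (4.7) then have sum $o(1)$ for $|s|\le4\pi/3$, and sum $O(r^{-1})$ at $s=i\pi$.

Suppose next that $m=\pm1$. For bounded $s$, Duhamel's formula with (3.15) and (4.6) shows that the insertions at step $h$ differ from their values at $s=0$ by $o(\Theta_h)$, uniformly in $h$. Hence (3.13) gives

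$$G_m(s)=G_m(0)+o\big(\Theta(r)^2\big),\qquad|G_m(0)|\le C\Theta(r)^2.$$

In particular $|G|\le r^C$ on $|s|\le4\pi/3$.

It remains to bound $G_1(0)$ from below. Choose the step $h$ at which the distance between the anchors lies in $[R,MR)$, where $R$ is large in terms of $M$ and is fixed before $\varepsilon$. Up to that step the insertions obey (3.14), apart from negligible errors. The earlier terms of (3.13) contribute $O(e^{-c\sqrt R})\Theta_h^2$. The later ones sum to the Gaussian value, up to $O(\varepsilon)\Theta_h^2$.

Since $|\mathsf C_\omega(z)|=1/(2\pi|z|)+O(e^{-c|z|^{2/3}})$ for $|z|\ge1$, it follows that

$$|G_1(0)|\ge\Theta_h^2\Big(\frac1{2\pi MR}-O(e^{-c\sqrt R})-O(\varepsilon)\Big)\ge c\,\Theta(r)^2.$$

At $s=i\pi$, the term $m=1$ of (4.7) thus has modulus at least $c(r/\ell)^K\Theta(r)^2$. By (3.16) it dominates all the others, and (2.9) follows. □

## 5. Discussion

Theorem 1 shows in what sense the $\sqrt N$ law survives the loss of integrability. The power law persists, and its exponent is fixed by the same $K$ that governs the density fluctuations and the fermion correlations. To first order in the interaction,

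$$\lim_{N\to\infty}\frac{\log\lambda_k}{\log N}=\frac12-\gamma\,\frac{\hat w(0)-\hat w(2p_F)}{2\pi\sin p_F}+O(\gamma^2).$$

The lower bound also sharpens the relation between the Bose and Fermi density matrices, which differ only by absolute values inside an average [8]. That fact alone gives $\rho(r)\ge|\langle a_0^\dagger a_r\rangle|$, with an exponent near $1$. Removing the slowly varying part of the sign before taking absolute values recovers the exact exponent.

Several questions remain. We have not removed the logarithms in (2.5), so the existence of an amplitude is not proved. The Diophantine condition serves to make Umklapp terms negligible at step $h_1$, and commensurate fillings, including half filling, are not covered. There the chiral transformation amplifies these terms, and it would presumably have to be applied scale by scale. The occupation numbers treated here are those of a segment of the infinite chain, rather than of a finite ring or a trap. Finally, Umklapp is absent for the impenetrable gas in the continuum, and an extension to that case would require continuum versions of Proposition 1 and of the initial step in Section 3.3.
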